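\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}
\newtheorem{Def}{Definition}[section]
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}

\def\R{{\mathbf R}}
\def\S{{\mathbf S}}
\def\e{\varepsilon}
\def\d{\partial}
\def\X{{\mathcal X}}
\def\cN{{\mathcal N}}
\def\cL{{\mathcal L}}
\def\cE{{\mathcal E}}
\def\cJ{{\mathcal J}}
\def\cA{{\mathcal A}}
\def\sh{{\mathsf h}}
\def\sM{{\mathsf M}}
\def\sx{{\mathsf x}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[On the persistence of oceanic eddies]{On the persistence of oceanic eddies:\\ exact anticyclones, and the absence of cyclones,\\ in shallow water on a rotating sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fully nonlinear shallow water equations on a rotating sphere, with or without a wind-driven zonal current, when the deformation radius $\e$ is small. We construct smooth eddies of size $\e$ and of arbitrary amplitude which travel around the sphere for all time without change of shape. They are exponentially localized and carry their water with them, and a suitable current holds them at rest. In the absence of a current, every subsonic circular anticyclone with nonzero mass anomaly is approximated by such eddies, at any latitude other than the equator and the poles.

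Conversely, we prove that no localized travelling eddy is close to a cyclone, whatever its distribution of potential vorticity, and we determine the speeds at which localized eddies exist. The construction combines a gluing argument with an analysis of the resonances with Rossby waves. The obstruction comes from a Carleman estimate.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the question which motivates the works \cite{CGPS} of Cheverry, Gallagher, Paul and Saint-Raymond and \cite{GPS} of Gallagher, Paul and Saint-Raymond: how can an oceanic eddy keep its shape for years, when waves of the same size disperse? We first present the model, then recall what those works prove and where they stop. Our results are stated in Section~\ref{results}.

\subsection{The model}
The ocean is a shallow layer of homogeneous inviscid fluid covering the unit sphere $\S^2$. We denote by $\lambda$ the longitude, by $\mu$ the sine of the latitude, by $K=\d_\lambda$ the eastward rotation field, and by $v^\perp$ the image of a tangent vector $v$ under a counterclockwise quarter turn. The height $h$ and the velocity $v$ satisfy
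\begin{equation}\label{SW}
\d_t h+\Div(hv)=0,\qquad
\d_t v+\nabla_v v+\frac{\mu}{\e^2}\,v^\perp+\frac1{\e^2}\nabla h=\tau .
\end{equation}
The parameter $\e$ is the ratio of the deformation radius at the pole to the radius of the planet. The stationary forcing $\tau$ maintains a macroscopic zonal current $h=1$, $v=\bar u$:
$$
\bar u=\omega(\mu)K,\qquad \tau=\nabla_{\bar u}\bar u+\e^{-2}\mu\,\bar u^\perp,\qquad \omega\in C^\infty([-1,1]).
$$
The case $\omega=0$ is the unforced system.

This is the scaling of \cite{CGPS,GPS}. Their system is obtained by replacing the sphere by a plane, replacing $\mu$ by a function $b(x_2)$, and writing $h=1+\e^3\eta$ and $v=\bar u+\e^2u$.

\subsection{Methods and results in \cite{CGPS} and \cite{GPS}}
Both papers diagonalize the linearized system microlocally into fast Poincar\'e waves, which disperse, and slow Rossby waves. Relative to the current, a Rossby wave of frequency $\xi/\e$ has zonal phase speed $b'/(|\xi|^2+b^2)$. On the sphere, the corresponding angular speeds are westward and fill the interval $]0,\mu^{-2}]$.

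For zonal currents, \cite{CGPS} exhibits a set of codimension one of trapped Rossby rays, and proposes them as a model for eddies. In \cite{GPS} the diagonalization and the dispersion of Poincar\'e waves are extended to two-dimensional currents, and Rossby waves are shown to remain bounded in latitude.

\subsection{Limitations of the linear approach}
Three features separate those results from the phenomenon to be explained.
\begin{itemize}
\item They are linear. The nonlinear theorem of \cite{CGPS} concerns couplings so weak that they disappear in the limit. In most observed eddies, on the contrary, the water turns faster than the eddy travels \cite{CSS}.
\item They hold on time intervals which are fixed before $\e$ tends to zero.
\item They confine waves to a region of size one, but do not preserve a structure of size $\e$. In particular they do not distinguish cyclones from anticyclones.
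\end{itemize}
In this paper $h-1$ is of order $1$, $v-\bar u$ is of order $1/\e$, and the solutions are exact for all time.

\subsection{On nonlinear eddies}
Much is known at a formal level. Solitary anticyclones were proposed by Petviashvili \cite{Pe}. The drift speed of an isolated eddy was computed from integral relations by Nof \cite{Nof} and by Cushman-Roisin, Chassignet and Tang \cite{CCT}. The work closest to ours is that of Nycander and Sutyrin \cite{NS}, who obtain steadily translating anticyclones on the betaplane by an asymptotic expansion around a circular vortex. It is argued in \cite{Ny,Mc} that cyclones cannot be steady, because they travel at the speed of a Rossby wave. The drift law and the asymmetry which we prove below are thus predictions of that literature.

The exact and rigorous results known to us concern reduced models. For quasi-geostrophic equations there are dipoles \cite{LR,LQZ}. For the incompressible Euler equation on a rotating sphere there are travelling waves, vortex caps and regularized point vortices \cite{CG,GHR,SZ}. We know of no earlier proof that the shallow water equations with a variable Coriolis parameter have a localized travelling monopolar eddy, nor of a proof of the obstruction for cyclones.

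\section{Main results and strategy of the proofs}\label{results}

\subsection{Travelling waves and vortices}
We fix a point $p_0$ with $\lambda(p_0)=0$ and $\mu(p_0)=\mu_0\in\,]0,1[$; the southern hemisphere follows by reflection. Let $d$ be the distance to $p_0$. Let $x\in\R^2$ be the stereographic coordinate centred at $p_0$, with $|x|=2\tan(d/2)$, the $x_1$ axis pointing east and the $x_2$ axis north. We set $y=x/\e$ and $r=|y|$. In this chart, vectors are written in the orthonormal frame parallel to the axes.

A \emph{travelling wave of speed $c$} is a smooth solution of \eqref{SW}, with $h>0$, which is stationary in the frame turning westwards with angular velocity $c$. We identify it with its value at $t=0$.

\begin{Def}
A sequence of travelling waves, with $\e\to0$ and bounded speeds, is \emph{localized} at $p_0$ if there are positive constants $\gamma$ and $C_k$ such that
\begin{equation}\label{loc}
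h\ge C_0^{-1},\qquad \big|(\e\nabla)^k\big(h-1,\ \e(v-\bar u)\big)\big|\le C_k\,e^{-\gamma d/\e}\quad\text{on }\S^2,\quad k\ge0 .
\end{equation}
A \emph{profile} of the sequence is a limit $(H,u)$ in $C^\infty_{\rm loc}(\R^2)$, along a subsequence, of $(h,\e(v-\bar u))$ seen as functions of $y$. It is \emph{trivial} if $(H,u)=(1,0)$.
\end{Def}

Passing to the limit in \eqref{SW}, one sees that a profile is a steady flow with constant Coriolis parameter:
\begin{equation}\label{fplane}
\Div(Hu)=0,\qquad u\cdot\nabla u+\mu_0u^\perp+\nabla H=0\quad\text{in }\R^2 .
\end{equation}
Its mass anomaly and its energy are
$$
M=\int_{\R^2}(H-1)\,dy,\qquad E=\frac12\int_{\R^2}\big(H|u|^2+(H-1)^2\big)\,dy .
$$
Every radial Schwartz function $\Omega$ defines a solution of \eqref{fplane} by
\begin{equation}\label{circ}
u=\Omega(r)\,y^\perp,\qquad H=1-\int_r^\infty t\,\Omega(t)\big(\mu_0+\Omega(t)\big)\,dt ,
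\end{equation}
and we always require $H>0$. This vortex is an \emph{anticyclone} if $\Omega<0$ everywhere, and a \emph{cyclone} if $\Omega>0$ everywhere. It is \emph{subsonic} if $|u|^2<H$ everywhere. We shall see in \eqref{virial} that $M+E>0$ for anticyclones and $M+E<0$ for cyclones.

\subsection{Statement of the main results and organization of the paper}

\begin{Thm}[Anticyclones persist]\label{exist}
Let $(H,u)$ be a subsonic anticyclone with $M\ne0$. Define $c_*$ by
\begin{equation}\label{drift}
\omega(\mu_0)+c_*=\frac1{\mu_0^2}\Big(1+\frac EM\Big),
\end{equation}
and assume that $\omega+c_*$ has no zero on $[-1,1]$; this is automatic if $\omega=0$. Let $\delta>0$.

There are positive constants $s_0,\e_0,\gamma,C_k$ and, for $0<\e\le\e_0$, a set $\Sigma_\e$ of measure at most $e^{-\gamma/\e}$, with the following property. For each $s\in[-s_0,s_0]\setminus\Sigma_\e$, system \eqref{SW} has a travelling wave $(h,v)$ of speed $c=c_*+s$ such that:
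\begin{enumerate}
\item the bounds \eqref{loc} hold;
\item as functions of $y$,
$$\big\|\big(h,\e(v-\bar u)\big)-(H,u)\big\|_{L^1\cap L^\infty(\{r\le1/\e\})}\le\delta ;$$
\item the disc $\{r\le1/\delta\}$ is surrounded by a closed streamline of $v+cK$. The water inside it therefore travels with the eddy for all time.
\end{enumerate}
The same statement holds with the speed fixed at $c=c_*$ and the current $\omega$ replaced by $\omega+s$.
\end{Thm}

There is no smallness or nondegeneracy assumption on the vortex. For instance $\Omega=-AT^{-2}e^{-r^2/T^2}$ is admissible for every $A>0$ if $T$ is large, and $H(0)$ is then close to $1+\mu_0A/2$.

\begin{Thm}[Cyclones do not]\label{rigid}
Let $\omega$ be any zonal current, and let $(H,u)$ be a nontrivial profile of a localized sequence of travelling waves. Then $M\neq0$, the speeds converge along the subsequence to the number $c_*$ given by \eqref{drift}, and
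$$M+E\ge0 .$$
In particular, every cyclone has a neighbourhood in $L^1\cap L^\infty$ which contains no profile.
\end{Thm}

Nothing is assumed here on the symmetry of the waves, on the topology of their streamlines, or on their potential vorticity. Together, the two theorems show that localized eddies exist exactly at the speeds which Rossby waves leave free.

\begin{Cor}\label{speeds}
Let $c_*$ be such that $\omega+c_*$ has no zero on $[-1,1]$. There is a sequence localized at $p_0$, with a nontrivial profile and with speeds tending to $c_*$, if and only if
$$\omega(\mu_0)+c_*\notin\ ]0,\mu_0^{-2}] .$$
Moreover, let $\omega>0$ on $[-1,1]$ and $\omega(\mu_0)>\mu_0^{-2}$. Then for small $\e$, and for all small $s$ outside a set of exponentially small measure, the current $\omega+s$ carries a stationary localized anticyclone at $p_0$.
\end{Cor}

The last assertion is a nonlinear form of the scenario described in \cite{CGPS}: the current stops the eddy, and creates a zone which exchanges no water with the rest of the ocean. We now describe the proofs.

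\subsubsection{The reduction}
In Section~\ref{scalar} the equation for travelling waves is reduced, in a classical way, to a quasilinear elliptic equation for a stream function. It contains a function $F$, which is imposed by the current on the streamlines going around the globe but is free on those which close up inside the eddy. This freedom is also the basis of \cite{LR,NS}.

\subsubsection{The construction of anticyclones}
Theorem~\ref{exist} is proved in Section~\ref{anti}. We use a Lyapunov--Schmidt reduction in the spirit of \cite{FW}, organized as a system of an inner and an outer problem as in \cite{DKW}. There are two specific difficulties.

First, the linearized operator at the vortex has a kernel which we cannot compute in general. We use the freedom in $F$ to compensate for it.

Second, Rossby waves become faster towards the equator. A westward eddy which outruns them at its own latitude still resonates with them elsewhere, and this is not seen by an expansion near the eddy. We show that the small eigenvalues of the outer operator move monotonically with the speed, and we discard a small set of speeds. Resonances were avoided by a similar choice of parameter in \cite{MM}.

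\subsubsection{The obstruction for cyclones}
Theorem~\ref{rigid} is proved in Section~\ref{cyc}. A momentum identity gives the drift law. If $M+E<0$, the stream function nearly solves a Helmholtz equation on the streamlines which leave the eddy, and a Carleman estimate forces it to be negligible there. No equation is available on the other streamlines, so we conclude by a continuity argument on the size of the region they occupy.

\section{Reduction to a scalar equation}\label{scalar}

\subsection{The steady equations}
Recall that $K^\perp=\nabla\mu$ and $\curl K=2\mu$. For a given speed $c$ we define the following functions of $\mu$:
$$
w=\omega+c,\qquad \bar\Psi=\int_{\mu_0}^\mu w,\qquad \bar q=\mu-\e^2\big((1-\mu^2)\omega\big)',
$$
$$
\bar B=\int_{\mu_0}^\mu\bar q\,w,\qquad P=1+\frac{\e^2}2(1-\mu^2)w^2+\bar B .
$$
Let $V=v+cK$. For a travelling wave the first equation of \eqref{SW} reads $\Div(hV)=0$, that is, $hV^\perp=\nabla\Psi$ for some function $\Psi$. We write $\phi=\Psi-\bar\Psi$, and we introduce the potential vorticity and the Bernoulli function
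$$
q=\frac{\mu+\e^2\curl v}{h},\qquad B=P-h-\frac{\e^2}2|V|^2 .
$$
For the current itself, $(\Psi,q,B)=(\bar\Psi,\bar q,\bar B)$. In general
\begin{equation}\label{hq}
hq=(1-2c\e^2)\mu-\e^2\Div\frac{\nabla\Psi}h .
\end{equation}
We have $\nabla_vv=(\curl v)v^\perp+\nabla|v|^2/2$ and, for a travelling wave, $\d_tv=c(\curl v)K^\perp+c\nabla(K\cdot v)$. Subtracting the equation satisfied by the current, we find that the second equation of \eqref{SW} is equivalent to
\begin{equation}\label{steady}
q\nabla\Psi=\nabla B .
\end{equation}
In particular $B$ and $q$ are constant along the trajectories of $V$.

\subsection{Two integral identities}
Let $Y$ be the rotation field of $\S^2$ around the axis orthogonal to the meridian plane of $p_0$, normalized so that $Y(p_0)$ is the unit northward vector. Thus $Y\mu(p_0)=(1-\mu_0^2)^{1/2}$.

\begin{Lem}\label{momentum}
Let $h>0$ be $C^1$ and let $\Psi$ be $C^2$. Define $V,q,B$ as above, without assuming \eqref{steady}. Then
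$$
\int_{\S^2}hY\cdot(q\nabla\Psi-\nabla B)=-\e^2\cJ,
$$
where
$$
\cJ=\frac1{\e^2}\int_{\S^2}\big((h-1)P'(\mu)+(1-2c\e^2)\phi\big)\,Y\mu .
$$
\end{Lem}

\begin{proof}
Since $Y$ is a Killing field,
$$
-\int Y\Psi\,\Div\frac{\nabla\Psi}h=\int\frac{Y|\nabla\Psi|^2}{2h}=\int\frac{|V|^2}2\,Yh,
\qquad -\int h\,YB=\int B\,Yh .
$$
By \eqref{hq}, the left-hand side of the identity is therefore
$$(1-2c\e^2)\int\mu\,Y\Psi+\int(P-h)\,Yh .$$
As $\int\mu\,Y\bar\Psi=\int h\,Yh=0$, an integration by parts gives the result.
\end{proof}

Next, let $(H,u)$ be a rapidly decaying solution of \eqref{fplane}, and let $\Phi$ be its decaying stream function, $Hu^\perp=\nabla\Phi$. Then
$$\Div(Hu\otimes u)+\nabla\Big(\mu_0\Phi+\frac{H^2-1}2\Big)=0 .$$
Taking the scalar product with $y$ and integrating, we get
\begin{equation}\label{virial}
M+E=-\mu_0\int_{\R^2}\Phi\,dy .
\end{equation}
For the vortex \eqref{circ} one has $\Phi=\int_r^\infty tH\Omega\,dt$, which gives the signs of $M+E$ announced above. Moreover
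\begin{equation}\label{moments}
M=-\pi\int_0^\infty r^3\,\Omega(\mu_0+\Omega)\,dr,\qquad \int_{\R^2}\Phi\,dy=\pi\int_0^\infty r^3H\Omega\,dr .
\end{equation}

\subsection{The elliptic equation}
For $\beta>\frac32|p|^{2/3}$, the equation $h+|p|^2/(2h^2)=\beta$ has exactly one root with $h^3>|p|^2$. This root is a smooth function $\sh(p,\beta)$. Given a smooth function $F$ of one variable and a function $\phi$, we set, whenever this makes sense,
$$
\Psi=\bar\Psi+\phi,\qquad h=\sh\big(\e\nabla\Psi,\ P-F(\Psi)\big),
$$
$$
N_F(\phi)=(1-2c\e^2)\mu-\e^2\Div\frac{\nabla\Psi}h-hF'(\Psi).
$$
Then $B=F(\Psi)$, and by \eqref{hq}
\begin{equation}\label{residual}
h\,(q\nabla\Psi-\nabla B)=N_F(\phi)\,\nabla\Psi .
\end{equation}
Solutions of $N_F(\phi)=0$ therefore give travelling waves.

Let $\sM^2=\e^2|\nabla\Psi|^2/h^3<1$. A variation $\varphi$ of $\phi$ produces the variation
$$-\frac{\e^2h^{-2}\nabla\Psi\cdot\nabla\varphi+F'(\Psi)\varphi}{1-\sM^2}$$
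of $h$. It follows that the differential of $N_F$ is the symmetric elliptic operator with quadratic form
\begin{equation}\label{form}
\int\frac{\e^2|\nabla\varphi|^2}h+\frac{\big(\e^2h^{-2}\nabla\Psi\cdot\nabla\varphi+F'(\Psi)\varphi\big)^2}{1-\sM^2}-hF''(\Psi)\varphi^2 .
\end{equation}

If $w$ has no zero on $[-1,1]$, we extend $\omega$ smoothly to $\R$, constant near $\pm\infty$, so that $w$ still has no zero. We then define $\bar F$ on $\R$ by $\bar F(\bar\Psi)=\bar B$, so that
$$\bar F'(\bar\Psi)=\bar q,\qquad \bar F''(\bar\Psi)=\bar q'/w .$$
We write $\bar N=N_{\bar F}$. For small $\e$ we have $\bar N(0)=0$. If we only know that $w(\mu_0)\ne0$, then $\bar F$ is defined near $0$, which is enough to define $\bar N(\phi)$ near $p_0$ for small $\phi$.

\subsection{The equation near the eddy}
Let $j^k\phi$ denote the derivatives of $\phi$ in $y$ of order at most $k$. In the stereographic chart,
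\begin{equation}\label{local}
N_F(\phi)=\cN(\e,x;\,j^2\phi),\qquad x=\e y .
\end{equation}
The function $\cN$ is smooth in all its arguments, including at $\e=0$, and in any parameter on which $F$, $\omega$ and $c$ depend smoothly. For $\e=0$ and $x=0$ it reduces to the planar operator
$$
N_F^0(\Phi)=\mu_0-\Div\frac{\nabla\Phi}H-HF'(\Phi),\qquad H=\sh\big(\nabla\Phi,1-F(\Phi)\big).
$$
The differential of $N_F^0$ is given by \eqref{form} with $(\e,\Psi,h)$ replaced by $(1,\Phi,H)$. If $Hu^\perp=\nabla\Phi$, the analogue of \eqref{residual} is
\begin{equation}\label{residual0}
H\,(u\cdot\nabla u+\mu_0u^\perp+\nabla H)=N_F^0(\Phi)\,\nabla\Phi .
\end{equation}
At $\e=0$ the function $\bar F$ satisfies $\bar F(0)=0$, $\bar F'(0)=\mu_0$ and $\bar F''(0)=1/w(\mu_0)$. Hence
\begin{equation}\label{helm}
N^0_{\bar F}(0)=0,\qquad dN^0_{\bar F}(0)=-\Delta+\mu_0^2-\frac1{w(\mu_0)} .
\end{equation}
The sign of the constant in \eqref{helm} is what separates anticyclones from cyclones.

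\section{Construction of the anticyclones}\label{anti}

We prove the two versions of Theorem~\ref{exist} together. In both of them $w=w_*+s$, where $w_*$ is a fixed function without zeros, and $\bar q-\mu$ is $\e^2$ times a smooth function of $(\mu,s)$. Let $w_0=w_*(\mu_0)$, and let $G$ be the function $\bar F$ at $\e=s=0$. By \eqref{drift},
$$
m^2:=\mu_0^2-\frac1{w_0}=\frac{\mu_0^2E}{M+E}>0 .
$$

We use the spaces
$$\X^k=\{f:\ e^{\gamma_0\langle y\rangle}f\in W^{k,2}(\R^2)\},$$
where $\gamma_0>0$ is small. The subscript $e$ denotes functions which are even in $y_1$. The uniformly local space $W^{2,2}_{\rm ul}(\R^2)$ is a Banach algebra, smooth functions act smoothly on it, and its elements are multipliers of $\X^2$. Hence, for any smooth function $n$, the map
\begin{equation}\label{nem}
(J,J',\sx)\mapsto n(\sx,J+J')-n(\sx,J')=J\cdot\int_0^1\d_Jn(\sx,J'+tJ)\,dt
\end{equation}
is smooth from $\X^2\times W^{2,2}_{\rm ul}\times W^{2,2}_{\rm ul}$ to $\X^2$.

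\subsection{Preparation of the vortex}
We keep $w_0$ fixed. For any circular vortex we set
$$
D(\Omega)=\mu_0w_0M+\int_{\R^2}\Phi\,dy .
$$
By \eqref{drift} and \eqref{virial}, $D$ vanishes at the vortex $\Omega$ of Theorem~\ref{exist}.

\begin{Prop}\label{prep}
There is a family of subsonic anticyclones $\Omega^a=\Omega^0+ag$, for $a$ near $0$, where $g\in C_c^\infty$ and $\Omega^0$ is as close to $\Omega$ as we wish in the Schwartz space, with the following properties.
\begin{enumerate}
\item The stream functions $\Phi^a$ coincide outside a fixed disc, and decay exponentially with all their derivatives.
\item $N^0_{G+\Gamma^a}(\Phi^a)=0$, where $\Gamma^a(z)$ is smooth in $(a,z)$ and vanishes for $z\ge-z_0$, for some $z_0>0$. The corresponding height is that of the vortex $\Omega^a$.
\item $D(\Omega^0)=0$, and $\d_aD(\Omega^a)\ne0$ at $a=0$.
\end{enumerate}
\end{Prop}

\begin{proof}
$\bullet$ We first construct a tail which matches the current. For small $\gamma_0$, the operator $m^2-\Delta$ is an isomorphism from $\X^4$ to $\X^2$. Let $Z\ge0$ be a nonzero radial function in $C_c^\infty(\{r<1\})$. By \eqref{helm} and the inverse function theorem, for small $t>0$ the equation $N_G^0(\Phi_\infty)=-tZ$ has a radial solution
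$$\Phi_\infty=-t(m^2-\Delta)^{-1}Z+O(t^2)\quad\text{in }\X^4 .$$
In particular $\Phi_\infty(1)<0$.

On $r\geq1$, Taylor's formula turns the equation into
$$-a_2\Phi_\infty''+a_1\Phi_\infty'+a_0\Phi_\infty=0,$$
with $a_2=1+O(t)$, $a_0=m^2+O(t)$ and $a_1$ bounded. So $\Phi_\infty$ has no positive local maximum and no negative local minimum in $]1,\infty[$. Since it tends to $0$, it is nonpositive there, and it is negative by uniqueness for this linear equation. At a critical point we would have $\Phi_\infty''<0$, and there would be a negative minimum further out. Hence $\Phi_\infty'>0$ on $]1,\infty[$. Differentiating the equation shows that all derivatives decay exponentially.

Let $H_\infty$ be the corresponding height, and let $\Omega_\infty=-\Phi_\infty'/(rH_\infty)<0$. By \eqref{residual0}, the relations \eqref{circ} hold for $(H_\infty,\Omega_\infty)$ on $r>1$.

\smallskip
$\bullet$ Next we attach this tail to $\Omega$. Let $0\leq g_0\in C_c^\infty(]0,1[)$ have integral one, and let $g=g_0(r-T)$ with $T$ large. The variation $\dot H$ of $H$ in the direction $g$ is $O(T)$, uniformly in $r$. By \eqref{moments},
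$$
\begin{aligned}
dD(\Omega)g&=\pi\int_0^\infty r^3\big(H-\mu_0^2w_0-2\mu_0w_0\Omega\big)g\,dr+\pi\int_0^\infty r^3\Omega\dot H\,dr\\
&=\pi T^3\big(1-\mu_0^2w_0+o(1)\big).
\end{aligned}
$$
Since $1-\mu_0^2w_0=-E/M\neq0$, we can fix $T$ so that $dD(\Omega)g\ne0$.

Let $\chi_1$ be smooth with values in $[0,1]$, equal to $1$ on $]-\infty,0]$ and to $0$ on $[1,\infty[$. Set
$$\Omega_R=\chi_1(r-R)\,\Omega+\big(1-\chi_1(r-R)\big)\Omega_\infty .$$
Then $\Omega_R<0$, and $\Omega_R\to\Omega$ in the Schwartz space as $R\to\infty$. The function $D(\Omega_R+ag)$ is a cubic polynomial in $a$. Its coefficients converge to those of $D(\Omega+ag)$, which has a simple zero at $a=0$. It therefore has a simple zero $a_R$, with $a_R\to0$.

We take $\Omega^0=\Omega_R+a_Rg$ with $R$ large. For $a$ near $0$, $\Omega^a$ is a subsonic anticyclone, and (3) holds. The height and the stream function are obtained by integrating from infinity, so $(H^a,\Phi^a)=(H_\infty,\Phi_\infty)$ for $r\ge R+1$. This gives (1).

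\smallskip
$\bullet$ Finally, $\d_r\Phi^a/r=-H^a\Omega^a$ is positive, including at $r=0$. Thus $r^2\mapsto\Phi^a$ is a diffeomorphism from $[0,\infty[$ onto $[\Phi^a(0),0[$, and every smooth radial function is a smooth function of $\Phi^a$. We define $\Gamma^a$ on this interval by
$$(G+\Gamma^a)(\Phi^a)=1-H^a-\tfrac12|u^a|^2 .$$
It is smooth in $(a,z)$, and it vanishes for $z\ge\Phi_\infty(R+1)$. We extend it by zero to $z\ge0$, and smoothly to $z\le\Phi^a(0)$. As the vortex is subsonic, $H^a$ is the root given by $\sh$. Then (2) follows from \eqref{residual0}.
\end{proof}

\subsection{The linearized operator at the vortex}
In this paragraph we write $\Phi=\Phi^0$, $H=H^0$, $F^0=G+\Gamma^0$ and $\cL=dN^0_{F^0}(\Phi)$. The operator $\cL$ is self-adjoint and uniformly elliptic, and its coefficients tend at infinity to those of $m^2-\Delta$. It is therefore Fredholm from $W^{4,2}$ to $W^{2,2}$, and its range is the orthogonal complement of its kernel.

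\begin{Lem}\label{kernel}
The kernel of $\cL$ in $W^{4,2}_e$ is spanned by $\d_2\Phi$ and by at most one radial function $\varphi_0$.
\end{Lem}

\begin{proof}
We use polar coordinates $(r,\theta)$ and integrate by parts the cross term of \eqref{form}. On the Fourier mode $f(r)e^{in\theta}$, the form of $\cL$ is a multiple of
$$
Q_n(f)=\int_0^\infty\Big(Af'^2+\frac{n^2}{Hr^2}f^2+Uf^2\Big)r\,dr,\qquad A=\frac1{H(1-\sM^2)}>0,
$$
where $U$ is bounded and independent of $n$. By translation invariance, $\Phi'(r)e^{i\theta}$ is in the kernel, and $\Phi'>0$ on $]0,\infty[$. Hence, for $f\in C_c^\infty(]0,\infty[)$,
$$
Q_n(f)=\int_0^\infty\Big(A\,\Phi'^2\,\big((f/\Phi')'\big)^2+\frac{n^2-1}{Hr^2}f^2\Big)r\,dr .
$$
For $n\neq0$ these functions are dense in the form domain. By Fatou's lemma, $Q_n(f)$ is at least the right-hand side on the whole form domain. So the kernel is trivial for $|n|\ge2$, and is spanned by $\Phi'$ for $|n|=1$.

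For $n=0$, the Wronskian $rA(f_1'f_2-f_1f_2')$ of two smooth solutions is constant and vanishes at $r=0$. The two solutions are thus proportional.
\end{proof}

The next lemma shows that a radial kernel is harmless, because $F$ can be changed inside the eddy.

\begin{Lem}\label{free}
For every radial $Z_0\in C_c^\infty(\R^2)$, there is $\Gamma_*\in C^\infty(\R)$, vanishing on a neighbourhood of $[0,\infty[$, such that
$$\d_\alpha N^0_{F^0+\alpha\Gamma_*}(\Phi)\big|_{\alpha=0}=Z_0 .$$
\end{Lem}

\begin{proof}
The variation of $H$ is $\dot H=-\Gamma_*(\Phi)/(1-\sM^2)$. The derivative to be computed is therefore
$$
\Div\frac{\dot H\,\nabla\Phi}{H^2}-\dot H\,(F^0)'(\Phi)-H\Gamma_*'(\Phi)=-\frac{H}{1-\sM^2}\,\Gamma_*'(\Phi)+b_0\,\Gamma_*(\Phi),
$$
where $b_0$ is smooth and radial. All the radial functions involved are smooth functions of $z=\Phi\in[\Phi(0),0[$. We thus have a regular linear differential equation for $\Gamma_*$, whose right-hand side vanishes near $z=0$. We take the solution which vanishes near $z=0$, and extend it to $\R$.
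\end{proof}

We choose $Z_1=\zeta(r)y_2$, with $0\le\zeta\in C_c^\infty(]0,\infty[)$ nonzero, so that $\int Z_1\d_2\Phi>0$. If $\varphi_0$ exists, we also choose a radial $Z_0\in C_c^\infty$ with $\int Z_0\varphi_0\ne0$. We take $\Gamma_*$ from Lemma~\ref{free}, and decrease $z_0$ so that $\Gamma_*(z)=0$ for $z\ge-z_0$. If $\varphi_0$ does not exist, the unknown $\alpha$ and the condition involving $Z_0$ are to be omitted in what follows.

The pairing between $(Z_0,Z_1)$ and $(\varphi_0,\d_2\Phi)$ is diagonal and invertible. By Lemma~\ref{kernel},
\begin{equation}\label{bordered}
(\varphi,\alpha,\ell)\mapsto\Big(\cL\varphi+\alpha Z_0-\ell Z_1,\ \int\varphi Z_0,\ \int\varphi Z_1\Big)
\end{equation}
is then an isomorphism from $W^{4,2}_e\times\R^2$ to $W^{2,2}_e\times\R^2$. Conjugation by $e^{\gamma_0\langle y\rangle}$ changes it by $O(\gamma_0)$ in norm. We fix $\gamma_0$ so small that \eqref{bordered} is an isomorphism from $\X^4_e\times\R^2$ to $\X^2_e\times\R^2$, and that $\Phi^a\in\X^4$.

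\subsection{Resonances with Rossby waves}
Let $W^k_\e$ be the Sobolev space $W^{k,2}$ of the sphere dilated by the factor $1/\e$. These spheres have uniformly bounded geometry, so product rules, embeddings and elliptic estimates are uniform in $\e$. Let $L=d\bar N(0)$. It depends on $\e$ and $s$ only.

\begin{Prop}\label{resonance}
There is $C$ such that the following holds for small $s_0$ and $\e$, and for $0<\vartheta\le1$. For all $s\in[-s_0,s_0]$ outside a set of measure at most $C\vartheta\e^{-2}$, the operator $L$ is invertible and
$$\|L^{-1}\|_{W^2_\e\to W^4_\e}\le C/\vartheta .$$
\end{Prop}

\begin{proof}
By \eqref{form}, $L$ is the self-adjoint operator on $L^2(\S^2)$ with form
$$
Q_s(\varphi)=\int\e^2|\nabla\varphi|^2+\frac{(\e^2w\nabla\mu\cdot\nabla\varphi+\bar q\varphi)^2}{1-\e^2(1-\mu^2)w^2}-\frac{\bar q'}w\,\varphi^2 .
$$
It satisfies
\begin{equation}\label{garding}
\|\e\nabla\varphi\|^2\le Q_s(\varphi)+C\|\varphi\|^2 .
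\end{equation}
Since $\d_sw=1$ and $\bar q-\mu=O(\e^2)$ with its derivatives,
$$
\d_sQ_s(\varphi)\ge\int\frac{\varphi^2}{w^2}-C\e\big(\|\e\nabla\varphi\|^2+\|\varphi\|^2\big).
$$
Using \eqref{garding}, we find $\kappa_0>0$ such that, for small $\e$,
$$\d_s\big(e^{C\e s}Q_s(\varphi)\big)\ge\kappa_0\|\varphi\|^2 .$$

Let $\nu_j(s)$ be the eigenvalues of $L$, in increasing order. By the min-max principle, $e^{C\e s}\nu_j(s)-\kappa_0s$ is nondecreasing. The set $\{s:|\nu_j(s)|\le\vartheta\}$ therefore has diameter at most $C\vartheta$. By \eqref{garding} and comparison with the Laplacian, this set is empty for $j\ge C\e^{-2}$. Outside the union of these sets, the norm of $L^{-1}$ on $L^2$ is at most $1/\vartheta$. Elliptic regularity concludes the proof.
\end{proof}

\subsection{The inner problem}
We now take
$$F=\bar F+\Gamma^a+\alpha\Gamma_* .$$
The function $\cN$ of \eqref{local} then also depends on $(s,a,\alpha)$. It is defined when $(\e,x,s,a,\alpha)$ is small and the jet is near the compact set $\{0\}\cup j^2\Phi^0(\R^2)$. We extend it by means of a cutoff equal to one near this set and invariant under the reflection $y_1\mapsto-y_1$. All our solutions stay in the region where the cutoff equals one.

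We treat the position $x$ and the outer solution as free parameters. Let $\sx\in W^{2,2}_{\rm ul}(\R^2;\R^2)$, with $\sx_1$ odd and $\sx_2$ even in $y_1$, and let $\psi\in W^{4,2}_e$. We look for $(\varphi,\alpha,\ell)\in\X^4_e\times\R^2$ such that
\begin{equation}\label{inner}
\begin{gathered}
\cN\big(\e,\sx(y);j^2(\varphi+\psi)\big)-\cN\big(\e,\sx(y);j^2\psi\big)=\ell Z_1\quad\text{on }\R^2,\\
\int(\varphi-\Phi^a)Z_0=\int(\varphi-\Phi^a)Z_1=0 .
\end{gathered}
\end{equation}
By \eqref{nem}, this is a smooth equation with values in $\X^2_e\times\R^2$. When $s$, $\e$, $\sx$ and $\psi$ vanish, it has the solution $(\Phi^a,0,0)$. At $a=0$ its differential with respect to the unknowns is \eqref{bordered}.

The implicit function theorem gives a solution $(\varphi,\alpha,\ell)$ for all $(a,s,\e,\sx,\psi)$ in a fixed neighbourhood of zero. It depends smoothly on these parameters, with bounded differential. In particular
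\begin{equation}\label{innerest}
\|\varphi-\Phi^a\|_{\X^4}+|\alpha|\le C\big(|s|+|\e|+\|\sx\|_{W^{2,2}_{\rm ul}}+\|\psi\|_{W^{4,2}}\big).
\end{equation}

\subsection{The outer problem}
We fix a small $a_0>0$ such that $D(\Omega^{a_0})$ and $D(\Omega^{-a_0})$ have opposite signs, and we let $|a|\le a_0$. We shall then choose $\varrho$ and $s_0$ small, and finally $\e\le\varrho$ small. In particular we require $|\bar\Psi|\le z_0/2$ on $\{|x|\le3\varrho\}$. Set
$$\vartheta=e^{-\gamma_0\varrho/(4\e)} .$$
Let $\Sigma_\e$ be the exceptional set of Proposition~\ref{resonance} for this $\vartheta$, and let $s\in[-s_0,s_0]\setminus\Sigma_\e$.

Let $\chi$ and $\tilde\chi$ be fixed radial cutoff functions of $x/\varrho$. We take $\chi=1$ near $\{|x|\le\varrho\}$, with support in $\{|x|<2\varrho\}$, and $\tilde\chi=1$ on $\{|x|\le2\varrho\}$, with support in $\{|x|<3\varrho\}$. Let $\phi_{\rm o}\in W^4_\e$ be even in $\lambda$, with norm at most $\vartheta^2$. We solve \eqref{inner} with
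$$\sx(y)=\tilde\chi\,\e y,\qquad \psi=\tilde\chi\,\phi_{\rm o} .$$
This is allowed because $\|\sx\|_{W^{2,2}_{\rm ul}}\le C\varrho$ and $\|\psi\|_{W^{4,2}}\le C\vartheta^2$. We then put
$$\phi=\chi\varphi+\phi_{\rm o} .$$

We define $N(\phi)$, and the corresponding $h$, by using $F$ on $\{|x|<2\varrho\}$ and $\bar F$ outside $\{|x|\le\varrho\}$. The two definitions agree on the annulus $\varrho<|x|<2\varrho$, because $|\Psi|<z_0$ there. For the same reason $N_F(\phi_{\rm o})=\bar N(\phi_{\rm o})$ on $\{|x|\le2\varrho\}$. So \eqref{inner} gives, on the whole sphere,
$$
N(\phi)=\ell Z_1+\bar N(\phi_{\rm o})+\cE .
$$
Here $\cE$ is supported in the annulus, where it equals
$$
\cE=\bar N(\chi\varphi+\phi_{\rm o})-\bar N(\phi_{\rm o})-\chi\big(\bar N(\varphi+\phi_{\rm o})-\bar N(\phi_{\rm o})\big).
$$

This is a smooth function of $j^2\varphi$ and $j^2\phi_{\rm o}$ which vanishes with $j^2\varphi$. Both $\varphi$ and its differential with respect to $\psi$ are bounded in $\X^4$, and on the annulus the weight is at least $e^{\gamma_0\varrho/\e}=\vartheta^{-4}$. Hence the map $\phi_{\rm o}\mapsto\cE$, from $W^4_\e$ to $W^2_\e$, is bounded by $C\vartheta^4$ and has Lipschitz constant at most $C\vartheta^4$. On the ball of radius $\vartheta^2$, the quadratic term $\bar N(\phi_{\rm o})-L\phi_{\rm o}$ is bounded by $C\vartheta^4$ and has Lipschitz constant at most $C\vartheta^2$.

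By Proposition~\ref{resonance}, the map
$$\phi_{\rm o}\mapsto-L^{-1}\big(\bar N(\phi_{\rm o})-L\phi_{\rm o}+\cE\big)$$
sends this ball into the ball of radius $C\vartheta^3$, and has Lipschitz constant at most $C\vartheta$. For small $\e$ it has a unique fixed point, which depends continuously on $a$. We have thus solved
\begin{equation}\label{almost}
N(\phi)=\ell Z_1\quad\text{on }\S^2 .
\end{equation}

\subsection{End of the proof of Theorem~\ref{exist}}
Let $v$ be defined by $h(v+cK)^\perp=\nabla\Psi$. The functions $h-1$ and $\e(v-\bar u)$ are smooth functions of $j^1\phi$ which vanish with it. By \eqref{innerest}, on $\{r\le1/\e\}$,
\begin{equation}\label{close}
|j^1(\phi-\Phi^a)|+|h-H^a|+|\e(v-\bar u)-u^a|\le C(\varrho+s_0)e^{-\gamma_0r}+C\vartheta^2 ,
\end{equation}
with $C$ independent of $\varrho$ and $s_0$. On the rest of the sphere, $\phi$ and $h-1$ are $O(\vartheta^2)$.

It remains to make $\ell$ vanish. Since $P'=\mu w+O(\e^2)$, the quantity $\cJ$ of Lemma~\ref{momentum} satisfies
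$$
\cJ=(1-\mu_0^2)^{1/2}D(\Omega^a)+O(\varrho+s_0)+O(\vartheta^2\e^{-2}).
$$
If $\varrho$, $s_0$ and then $\e$ are small, $\cJ$ has opposite signs at $a=\pm a_0$. As it is continuous in $a$, it vanishes for some $a$. For this value, Lemma~\ref{momentum}, \eqref{residual} and \eqref{almost} give
$$\ell\int_{\S^2}Z_1\,Y\Psi=0 .$$
By \eqref{close}, $\e^{-1}\int_{\S^2}Z_1Y\Psi$ is close to $\int_{\R^2}Z_1\d_2\Phi^0>0$. Hence $\ell=0$ and $N(\phi)=0$.

On the dilated sphere, $\phi$ is bounded in $C^{2,1/2}$, and it solves a uniformly elliptic equation whose nonlinearity is smooth uniformly in $\e$. By Schauder estimates, all the derivatives $(\e\nabla)^k\phi$ are bounded. In particular $(h,v)$ is a travelling wave. Moreover, since $d\le\pi$,
$$|\phi|\le Ce^{-\gamma_0d/\e}+C\vartheta^2\le Ce^{-2\gamma d/\e}$$
for some $\gamma>0$. Interpolation on balls of radius $\e$ gives \eqref{loc}. The set $\Sigma_\e$ has measure at most $C\vartheta\e^{-2}$, which is at most $e^{-\gamma/\e}$ after decreasing $\gamma$ and $\e_0$.

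Point (2) follows from \eqref{close}, if $\Omega^0$ is close enough to $\Omega$ and $a_0,\varrho,s_0$ are small. Finally, on the annulus $1/\delta\le r\le1/\delta+2$, the function $\Psi$ is $C^1$-close to $\Phi^a$, whose radial derivative is bounded from below. So in this annulus the level set $\{\Psi=\Phi^a(1/\delta+1)\}$ is a closed curve around the origin. This proves (3). \qed

\section{The obstruction for cyclones}\label{cyc}

We consider a localized sequence with profile $(H,u)$. After a further extraction the speeds converge to some $c_0$, and we now set $w_0=\omega(\mu_0)+c_0$. We have
$$\e\nabla\phi=\big(h\,\e(v-\bar u)+\e(h-1)wK\big)^\perp .$$
We normalize $\phi$ to vanish at the antipode of $p_0$. Integrating along geodesics, we see that $\phi$ and all its derivatives $(\e\nabla)^k\phi$ are $O(e^{-\gamma d/\e})$. As a function of $y$, $\phi$ converges to the stream function $\Phi$ of the profile.

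\subsection{The drift law}
By \eqref{steady} and Lemma~\ref{momentum}, $\cJ=0$. By dominated convergence, $\mu_0w_0M+\int\Phi=0$. In view of \eqref{virial}, this is
\begin{equation}\label{drift2}
\mu_0^2\,w_0\,M=M+E .
\end{equation}

\subsection{Eddies cannot travel at the speed of a Rossby wave}

\begin{Prop}\label{rellich}
If $0<\mu_0^2w_0<1$, the profile is trivial.
\end{Prop}

\begin{proof}
Let $R=R_\e\ge0$ be the smallest number such that
\begin{equation}\label{defR}
|h-1|+\sum_{k\le2}|(\e\nabla)^k\phi|\le\e^2\quad\text{on }\{r>R\}.
\end{equation}
By localization, $R\le C|\log\e|$. If $R>0$, equality holds in \eqref{defR} at some point with $r=R$. We shall prove that the left-hand side is $O(\e^\infty)$ on $\{r=R\}$. This forces $R=0$ for small $\e$, and the proposition follows. We set
$$
\eta=\e^{1/20},\qquad \sigma=\e^{-1/10},\qquad \cA=\{R+\eta\le r\le2\e^{-1/5}\},
$$
and we denote by $\gamma'$ various positive constants.

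\smallskip
$\bullet$ We first show that the streamlines through $\cA$ leave the eddy. Let $p\in\cA$, with longitude in $[-\pi,\pi]$. We follow the trajectory of $V$ from $p$, forwards if $\lambda(p)\ge0$ and backwards otherwise.

The function $\bar\Psi+\phi$ is constant along this trajectory, and $\bar\Psi'\ge w_0/2$ near $\mu_0$. So, as long as the trajectory stays in $\{r>R\}$, \eqref{defR} gives
$$|\mu-\mu(p)|\le C\e^2,\qquad V=wK+O(\e).$$
In particular $|\lambda|$ increases at a rate bounded from below. On a circle of latitude, $d$ is an increasing function of $|\lambda|\le\pi$. Hence $d\ge d(p)-C\e^2$ along the trajectory, which gives $r\ge R+\eta-C\e>R$. The trajectory therefore stays in $\{r>R\}$ until it reaches the meridian $|\lambda|=\pi$.

At that point $d$ is bounded from below, because $\mu_0<1$. So $\phi$, $q-\bar q$ and $B-\bar B$ are $O(e^{-\gamma'/\e})$ there. Since $\Psi$, $q$ and $B$ are constant along the trajectory, we conclude that
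$$
q-\bar F'(\Psi)=O(e^{-\gamma'/\e}),\qquad B-\bar F(\Psi)=O(e^{-\gamma'/\e})\quad\text{on }\cA .
$$
By \eqref{steady}, the gradient of $B-\bar F(\Psi)$ is $(q-\bar F'(\Psi))\nabla\Psi$, so it obeys the same bound.

On $\cA$ the height is close to $1$, so $h=\sh(\e\nabla\Psi,P-B)$. It follows that
\begin{equation}\label{hphi}
h=\sh\big(\e\nabla\Psi,P-\bar F(\Psi)\big)+O(e^{-\gamma'/\e})\quad\text{in }C^1(\cA).
\end{equation}
By \eqref{hq}, $\bar N(\phi)=O(e^{-\gamma'/\e})$ on $\cA$. We now use \eqref{local} and \eqref{helm}, together with $\bar N(0)=0$ and the bounds $|x|\le2\e^{4/5}$ and $|j^2\phi|\le C\e^2$. This gives
\begin{equation}\label{helmineq}
|(\Delta_y+\kappa^2)\phi|\le C\e^{4/5}|j^2\phi|+Ce^{-\gamma'/\e}\quad\text{on }\cA ,
\end{equation}
where $\kappa^2=1/w(\mu_0)-\mu_0^2$ has a positive limit by assumption.

\smallskip
$\bullet$ We next show that $\phi$ is negligible just outside $\{r\le R\}$. Let $\chi$ be a cutoff supported in $\cA$, equal to one for $R+2\eta\le r\le\e^{-1/5}$, whose derivatives of order $k$ are $O(\eta^{-k})$. Let $f=\chi\phi$. By Proposition~\ref{carleman} of the Appendix, with norms in $L^2(dy)$,
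$$
\|r^\sigma j^2f\|\le C\e^{-1/2}\,\|r^\sigma(\Delta+\kappa^2)f\| .
$$
We insert \eqref{helmineq}. The term $C\e^{4/5}|j^2f|$ is absorbed by the left-hand side. The terms containing derivatives of $\chi$ are supported either in $\{r\le R+2\eta\}$, where $j^2\phi$ is bounded, or in $\{r\ge\e^{-1/5}\}$, where it is $O(e^{-\gamma'\e^{-1/5}})$. Therefore
$$
\|r^\sigma f\|\le\e^{-C}\Big((R+2\eta)^\sigma+(2\e^{-1/5})^\sigma e^{-\gamma'\e^{-1/5}}\Big).
$$
We divide by $(R+3\eta)^\sigma$ and use $\eta\le R+3\eta\le C|\log\e|$. The norm of $\phi$ in $L^2(\{R+3\eta\le r\le R+5\eta\})$ is then at most
$$
\e^{-C}\Big(\exp\Big(-\frac{\e^{-1/20}}{C|\log\e|}\Big)+\exp\big(C\e^{-1/10}|\log\e|-\gamma'\e^{-1/5}\big)\Big)=O(\e^\infty).
$$

\smallskip
$\bullet$ Finally we return to the circle $\{r=R\}$. Let $y^0$ be a point of this circle, and let $y^1$ be the point of the same ray with $r=R+4\eta$. All derivatives of $\phi$ in $y$ are bounded uniformly in $\e$. Hence, for each $n$, the Taylor polynomial of degree $n$ of $\phi$ at $y^1$ has norm $O(\eta^{n+2})$ in $L^2(\{|y-y^1|\le\eta\})$.

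By equivalence of norms on polynomials and by Taylor's formula, the derivatives of $\phi$ of order $k\le n$ are $O(\eta^{n+1-k})$ on $\{|y-y^1|\le4\eta\}$. As $n$ is arbitrary, $j^2\phi=O(\e^\infty)$ on this disc, which contains $y^0$.

By \eqref{hphi}, $h-1=O(\e^\infty)$ on $\{|y-y^1|\le\eta\}$. The same Taylor argument then gives $h(y^0)-1=O(\e^\infty)$. All these bounds are uniform in $y^0$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
For a nontrivial profile $E>0$, so \eqref{drift2} gives $M\ne0$. It then determines $c_0$, which is the number $c_*$ of \eqref{drift}. Since this holds for every limit point, the speeds converge.

If $M+E<0$, then $M<M+E<0$, and $\mu_0^2w_0=(M+E)/M$ lies in $]0,1[$. This contradicts Proposition~\ref{rellich}. Finally, the condition $M+E<0$ is open in $L^1\cap L^\infty$, and cyclones satisfy it by \eqref{virial}.
\end{proof}

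\begin{proof}[Proof of Corollary~\ref{speeds}]
Let $w_0=\omega(\mu_0)+c_*\neq0$. The values $0<\mu_0^2w_0<1$ are excluded by Proposition~\ref{rellich}. The value $\mu_0^2w_0=1$ is excluded by \eqref{drift2}, since $E>0$.

Conversely, consider $\Omega=-Ae^{-r^2/T^2}$, with $A$ in a compact subset of $]0,\infty[$. For small $T$ this is a subsonic anticyclone with $H=1+O(T^2)$. By \eqref{virial} and \eqref{moments},
$$
M=\pi T^4\Big(\frac{\mu_0A}2-\frac{A^2}8\Big),\qquad M+E=\pi T^4\,\frac{\mu_0A}2\,\big(1+O(T^2)\big).
$$
So $M/(M+E)=1-A/(4\mu_0)+O(T^2)$. By continuity in $A$, this ratio takes every value in $]-\infty,1[$. If $w_0\notin[0,\mu_0^{-2}]$, we can therefore choose an anticyclone for which it equals $1/(\mu_0^2w_0)$, and this is \eqref{drift}.

We apply Theorem~\ref{exist} with $\delta$ small, choosing $s\notin\Sigma_\e$ which tends to zero with $\e$. This gives the required sequence. The last assertion is the second version of Theorem~\ref{exist}, with $c_*=0$.
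\end{proof}

\subsection{Perspectives}
We have not studied the stability of the eddies of Theorem~\ref{exist}. That theorem also excludes critical latitudes, where $\omega+c$ vanishes and the operator $L$ becomes singular. For the non zonal currents of \cite{GPS}, the forcing is in general not a gradient. Potential vorticity is then not conserved, and the reduction of Section~\ref{scalar} is not available.

Theorem~\ref{rigid} concerns exponentially localized travelling waves. It is compatible with cyclones which decay slowly by radiation, as in \cite{Mc}, and it does not rule out steady cyclones accompanied by a weak field of Rossby waves. It would be interesting to prove either behaviour, and to extend both theorems to stratified models.

\section*{Appendix: a Carleman estimate}
\setcounter{section}{1}\setcounter{Def}{0}\renewcommand{\thesection}{\Alph{section}}

The first inequality below is classical, see \cite[Section 14.7]{Ho}. We include its short proof.

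\begin{Prop}\label{carleman}
Let $\kappa>0$, $\sigma\ge1$, and let $f\in C_c^\infty(\R^2\setminus\{0\})$ be real. Then
$$
4\sigma\kappa^2\,\|r^\sigma f\|^2\le\|r^{\sigma+1}(\Delta+\kappa^2)f\|^2 .
$$
If $f$ is supported in $\{\eta\le r\le R_1\}$, with $\eta\le1\le R_1$, then
$$
\|r^\sigma j^2f\|\le C\,(\sigma/\eta)^2R_1\,\|r^\sigma(\Delta+\kappa^2)f\| ,
$$
where $C$ is uniform for $\kappa$ in compact subsets of $]0,\infty[$.
\end{Prop}

\begin{proof}
Let $r=e^t$ and $g=r^\sigma f$. Then
$$
r^{\sigma+2}(\Delta+\kappa^2)f=Sg-2\sigma\d_tg,\qquad S=\d_t^2+\d_\theta^2+\sigma^2+\kappa^2e^{2t}.
$$
In $L^2(dt\,d\theta)$ we have
$$
\|Sg-2\sigma\d_tg\|^2\ge-4\sigma\langle Sg,\d_tg\rangle=4\sigma\kappa^2\int e^{2t}g^2\,dt\,d\theta .
$$
Since $dy=e^{2t}dt\,d\theta$, this is the first inequality.

On $\{r\ge\eta\}$, the derivatives of $r^\sigma$ of order $k\le2$ are $O((\sigma/\eta)^kr^\sigma)$. The elliptic estimate for $g$ in $L^2(dy)$ and interpolation therefore give
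$$\|r^\sigma j^2f\|\le C\big(\|r^\sigma\Delta f\|+(\sigma/\eta)^2\|r^\sigma f\|\big).$$
Combining this with the first inequality yields the second.
\end{proof}

\end{document}
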